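\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\def\defin#1{\textbf{\emph{#1}}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\F{\mathbb{F}}
\newcommand\FP{\mathrm{FP}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator\rk{rk}
\DeclareMathOperator\id{id}
\DeclareMathOperator\Hom{Hom}

\begin{document}

\title{On the Singer conjecture for a-T-menable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Singer conjecture, in all dimensions, for the closed aspherical manifolds whose fundamental group is a-T-menable. We also prove that if an a-T-menable group of type $\FP_k$ acts freely and properly on a contractible manifold of dimension less than $2k$, then its $k$-th $\ell^2$-Betti number vanishes. The main tool is a normal form for matrices over crossed products, obtained by ordering the group with a Gaussian field.
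\end{abstract}

\begin{center}
\textbf{Résumé}\medskip

\begin{minipage}{0.85\linewidth}
\small Nous démontrons la conjecture de Singer pour les variétés fermées asphériques dont le groupe fondamental a la propriété de Haagerup, ainsi qu'un énoncé analogue pour les variétés non compactes. La preuve repose sur une réduction des matrices, guidée par un champ gaussien sur le groupe.
\end{minipage}
\end{center}

\noindent\textbf{Keywords:} $\ell^2$-Betti numbers, Singer conjecture, Haagerup property, aspherical manifolds, action dimension, measured group theory.

\noindent\textbf{MSC:} 20J05, 37A20, 57P10, 20F65.

\section{Presentation of the results}

According to the Singer conjecture, the fundamental group $\Gamma$ of a closed aspherical $d$-manifold should satisfy
\[
\beta_k^{(2)}(\Gamma)=0\quad\text{for every } k\neq d/2 .
\]
The classical cases are locally symmetric spaces, K\"ahler hyperbolic manifolds, manifolds with amenable fundamental group and $3$-manifolds; see \cite[Chapter 11]{Luc02}. Davis and Okun \cite{DO01} treated right-angled Coxeter groups up to dimension $4$. Two recent preprints go much further. One settles dimension $4$ \cite{OAI26}. In the other, Choi \cite{Cho26} settles all dimensions when $\Gamma$ virtually embeds in a right-angled Artin group.

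Measured group theory offers another approach. Gaboriau and No\^us \cite[Theorem 1.4]{GN21} used probability measure preserving (pmp) actions to control $\beta_d^{(2)}$ and $\beta_{d-1}^{(2)}$ for the subgroups of aspherical $d$-manifold groups. They asked whether the ergodic dimension of a closed aspherical $d$-manifold group is at most $(d+1)/2$ \cite[Question 7.1]{GN21}. A positive answer in all dimensions would imply the Singer conjecture (when $d$ is odd, apply it to the square of the manifold). We show here that pmp actions do reach the middle dimension when the group is a-T-menable.

A countable group is \defin{a-T-menable}, or has the \defin{Haagerup property}, if the constant function $1$ is a pointwise limit of positive definite functions that vanish at infinity \cite{CCJJV}. This class contains the amenable groups, the discrete subgroups of $\mathrm{SO}(n,1)$ and $\mathrm{SU}(n,1)$, and all groups acting metrically properly on CAT(0) cube complexes or on spaces with measured walls. It is stable under subgroups, finite index overgroups, finite direct products and free products.

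\subsection{Closed aspherical manifolds}

\begin{theorem}\label{th:singer}
Let $M$ be a closed aspherical topological $d$-manifold whose fundamental group $\Gamma$ is a-T-menable. Then
\[
\beta_k^{(2)}(\Gamma)=0\quad\text{for every } k\neq d/2 .
\]
In particular, if $d=2n$ then $(-1)^n\chi(M)=\beta_n^{(2)}(\Gamma)\geq 0$.

The same vanishing holds for every a-T-menable group $\Gamma$ of type $\FP_\infty$ that satisfies mod $2$ Poincaré duality in dimension $d$.
\end{theorem}

Here \defin{mod $2$ Poincaré duality} means that there are isomorphisms $H^j(\Gamma;N)\simeq H_{d-j}(\Gamma;N)$, natural in the $\F_2\Gamma$-module $N$.

Right-angled Artin groups are a-T-menable, so Theorem~\ref{th:singer} extends Choi's theorem on the usual $\ell^2$-Betti numbers. It also covers every closed nonpositively curved cubical manifold, with no specialness assumption. Choi's groups are residually finite, and his proof takes place in a division ring containing the group algebra of a finite index subgroup. We need neither property, and the gain in generality is large:

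\begin{proposition}\label{prop:examples}
Every a-T-menable group with a finite classifying space embeds in an a-T-menable group which is the fundamental group of a closed aspherical manifold.
\end{proposition}

Starting from a Burger--Mozes simple group \cite{BM00}, for instance, one gets manifolds covered by Theorem~\ref{th:singer} whose fundamental group is not residually finite. Theorem~\ref{th:singer} is proved in Section~\ref{sect:char0} and Proposition~\ref{prop:examples} in Section~\ref{sect:examples}.

\subsection{Non-compact manifolds and subgroups}

The action dimension conjecture of Davis and Okun \cite{DO01} (see also \cite{OS16}) drops the compactness assumption. It predicts that a group acting properly on a contractible $d$-manifold has no $\ell^2$-homology above degree $d/2$.

\begin{theorem}\label{th:action}
Let $\Gamma$ be an a-T-menable group acting freely and properly on a topological $d$-manifold which is contractible, or merely $\F_2$-acyclic. If $k>d/2$ and $\Gamma$ is of type $\FP_k$, then $\beta_k^{(2)}(\Gamma)=0$.
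\end{theorem}

Products of surface groups show that the bound $d/2$ is sharp. The field $\F_2$ cannot be replaced by $\Q$. Indeed, by Avramidi \cite{Avr18}, a product of $k\geq 4$ free groups of rank $2$ acts freely and properly on a $\Q$-acyclic manifold of dimension $k+3$.

Passing to covering spaces gives a statement on subgroups, with no analytic assumption on the ambient group.

\begin{corollary}\label{cor:subgroups}
Let $\Lambda$ be an a-T-menable subgroup of the fundamental group of an aspherical $d$-manifold. If $k>d/2$ and $\Lambda$ is of type $\FP_k$, then $\beta_k^{(2)}(\Lambda)=0$.
\end{corollary}

For such subgroups, the degrees $d$ and $d-1$ of \cite[Theorem 1.4]{GN21} are thus replaced by the whole upper half of the range. Theorem~\ref{th:action} is proved in Section~\ref{sect:char0}.

\subsection{A measured contraction}

Both theorems come from a statement in characteristic $2$. Given a pmp action $\Gamma\curvearrowright(\Omega,\mu)$ and a coefficient ring $K$, let $R$ be the algebraic crossed product of the simple $K$-valued functions on $\Omega$ by $\Gamma$. A \defin{based module} is a finite direct sum $P=\bigoplus_i R1_{U_i}$ with $U_i\subset\Omega$ measurable. Its \defin{size} is $|P|=\sum_i\mu(U_i)$. Details are given in Section~\ref{sect:based}.

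\begin{theorem}[Contraction off the middle degree]\label{th:contraction}
Let $\Gamma$ be a-T-menable and let $(E_*,\partial)$ be a free resolution of $\Z$ over $\Z\Gamma$. Assume one of the following:
\begin{enumerate}
\item[(a)] $\Gamma$ acts freely and properly on an $\F_2$-acyclic $d$-manifold, $k>d/2$, and $E_j$ is finitely generated for $j\leq k$;
\item[(b)] $\Gamma$ satisfies mod $2$ Poincaré duality in dimension $d$, $k\neq d/2$, and every $E_j$ is finitely generated.
\end{enumerate}
Then for every $\eps>0$ there is a pmp action of $\Gamma$ such that, with $K=\F_2$ and $P_j=R\otimes_{\Z\Gamma}E_j$, one can write
\[
\id_{P_k}=b\,\partial_k+\partial_{k+1}\,b'+f ,
\]
where $b,b',f$ are $R$-linear and $f$ factors through a based module of size $<\eps$.
\end{theorem}

This is proved in Section~\ref{sect:contraction}. It is an approximate, mod $2$ counterpart of the bound asked for by Gaboriau and No\^us. We do not bound the ergodic dimension itself, and the error term $f$ prevents us from passing to arbitrary subgroups as they do.

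\begin{question}
Can the assumption $\FP_k$ be removed from Corollary~\ref{cor:subgroups}?
\end{question}

\subsection{A normal form for matrices}

The Haagerup property enters through a version of Gaussian elimination. Based modules come with a basis. An invariant part $T$ of the basis of $P$ spans a based summand $P_T$, whose size is denoted by $|T|$.

\begin{theorem}[Normal form]\label{th:normal}
Let $\Gamma$ be a-T-menable, let $K$ be a countable field, let $a\colon P\to Q$ be a homomorphism of based modules and let $\eps>0$. After an extension of the pmp action, there are an automorphism $\theta$ of $P$, an invariant partition $T\sqcup D\sqcup J$ of the basis of $P$ and an invariant part $Y$ of the basis of $Q$ such that:
\begin{enumerate}
\item $|J|<\eps$, $|Y|<\eps$ and $|T|\leq|Q|$;
\item the restriction of $a\theta$ to $P_T$ has a left inverse;
\item $a\theta(P_D)\subset Q_Y$.
\end{enumerate}
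\end{theorem}

This is proved in Section~\ref{sect:normal}. We order $\Gamma$ by the values of a slowly varying Gaussian field, and we try to lower the leading term of each column of $a$ using the columns that precede it. Since the order is dense, an optimal reduction need not exist. The decay of the covariance makes this failure unlikely (Lemma~\ref{lem:pairing}).

Several ingredients are borrowed. The most important is Choi's diagonal argument \cite[Lemma 4.3 and Proposition 4.4]{Cho26}, which uses Steenrod's $\smile_i$-products to pass from $N\otimes N$ to $N$. Proposition~\ref{prop:diagonal} is an adaptation of it. Choi feeds this argument with a Tor-vanishing theorem for Hughes-free division rings. Our substitute is Proposition~\ref{prop:tor}, and the return to characteristic $0$ needs a separate argument (Proposition~\ref{prop:lift}). Based modules are essentially the marked projective modules of \cite{LLMSU}, and crossed products are applied to mod $p$ Betti numbers in \cite{Che26}. The pairing of columns with rows is that of persistent homology \cite{Bar94}. The use of invariant random orders to compute entropy goes back to Kieffer \cite{Kie75}, and elimination along a height function is familiar from Novikov rings \cite{Kie20}. For a characterization of the Haagerup property by invariant percolations, see \cite{MR23}.

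\section{Based modules}\label{sect:based}

Let $\Gamma\curvearrowright(\Omega,\mu)$ be a pmp action on a standard probability space, not necessarily free, and let $K$ be a countable commutative ring. Let $A$ be the ring of measurable functions $\Omega\to K$ taking finitely many values, modulo null sets, and let $R=A\rtimes\Gamma$. Modules are left modules. An \defin{extension} is a pmp action $\Omega'$ with an equivariant measure preserving map $\Omega'\to\Omega$. Based modules and their homomorphisms pull back to $\Omega'$, with the same sizes, and we keep the same names for them.

The based module $P=\bigoplus_{i=1}^nR1_{U_i}$ has a fiber $P_\omega$ at each $\omega\in\Omega$: the free $K$-module on
\[
I_\omega=\{(g,i)\in\Gamma\times\{1,\dots,n\} : \omega\in gU_i\}.
\]
The family $(I_\omega)$ is the \defin{basis} of $P$. A basis vector $e=(g,i)$ has \defin{position} $g_e=g$ and \defin{index} $i$. An element $\gamma\in\Gamma$ sends $(g,i)\in I_\omega$ to $(\gamma g,i)\in I_{\gamma\omega}$. An invariant measurable part of the basis is determined by its vectors at position $1$, that is, by subsets $U_i'\subset U_i$. It spans the summand $\bigoplus R1_{U_i'}$.

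The homomorphisms $a\colon P\to Q$ are exactly the equivariant measurable families of linear maps $P_\omega\to Q_\omega$ whose matrix entries $a(v,e)$ take finitely many values and vanish unless $g_v\in g_e\Sigma$, for some finite $\Sigma\subset\Gamma$. Transposing the matrices gives a homomorphism $a^t\colon Q\to P$.

We use the mass transport principle in the following form. If an equivariant measurable relation between two invariant sets $T,T'$ of basis vectors relates each vector of $T'$ to at least one vector of $T$, and each vector of $T$ to at most $c$ vectors of $T'$, then $|T'|\leq c|T|$. In particular, equivariant measurable bijections preserve sizes.

For $R$-modules $N,N'$, the group $\Gamma$ acts diagonally on $N\otimes_AN'$. If $P$ is based, then $P\otimes_AN$ is induced from the trivial subgroup, so it has no higher group homology. Its coinvariants are
\begin{equation}\label{eq:coinv}
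(P\otimes_AN)_\Gamma=\bigoplus_i1_{U_i}N=\Hom_R(P,N).
\end{equation}
Under this identification, $a\colon P\to Q$ induces the map $\xi\mapsto\xi\circ a^t$.

When $K=\Z$ or $\Q$, a homomorphism $a$ has a \defin{von Neumann rank} $\rk a$, the dimension of the closure of its image over the von Neumann algebra $L^\infty(\Omega)\rtimes\Gamma$. This rank is subadditive and satisfies $\rk(ab)\leq\min(\rk a,\rk b)$ and $\rk\id_P=|P|$. It is unchanged by extensions. For matrices over $\Z\Gamma$ it is thus the usual rank over the group von Neumann algebra.

\section{Proof of Theorem~\ref{th:normal} on the normal form}\label{sect:normal}

\subsection{Gaussian heights}

Let $\varphi\colon\Gamma\to\R$ be positive definite and vanishing at infinity, with $\varphi(1)=1$ and $\varphi(g)<1$ for $g\neq1$. As $\Gamma$ is a-T-menable, such a $\varphi$ can be chosen arbitrarily close to $1$ on any finite set. (Normalize, take real parts, and mix with a small multiple of the Dirac function at $1$.) This is what we mean below by ``$\varphi$ close enough to $1$''.

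Let $h\colon\Gamma\to\R$ be the centered Gaussian field with covariance $\varphi(g^{-1}g')$, independent of $\omega$. Its law is invariant, so the pairs $(\omega,h)$ form an extension of $\Omega$. Almost surely, $h$ is injective.

The \defin{height} of a basis vector $e$ is $h(e)=h(g_e)$. We order the basis vectors by height and, at equal position, by index. This total order $\prec$ is equivariant. The height of a vector is the largest height in its support, and the zero vector has height $-\infty$.

For use in Section~\ref{sect:char0}, we allow two kinds of coefficients: either $K$ is a countable field, and we put $m=1$, or $K=\Z/2^m$. A \defin{monomial} is a pair $(e,j)$, where $e$ is a basis vector and $0\leq j<m$. Monomials are ordered first by $e$, then by decreasing $j$. The \defin{leading monomial} of a non-zero vector is $(e,j)$, where $e$ is the largest element of its support and $j$ is the $2$-adic valuation of the coefficient of $e$. Over a field we put $j=0$ and identify monomials with basis vectors. Invariant sets of monomials have a size, and the set of all monomials of $P$ has size $m|P|$.

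Fix $a\colon P\to Q$ and $t>0$. For a monomial $x=(e,j)$ of $P_\omega$, put
\[
\lambda(x)=\inf\{\text{height of } az \;:\; z\in P_\omega \text{ has leading monomial } x\}.
\]
We call $x$ \defin{deep} if $\lambda(x)<h(e)-t$. We call it \defin{paired} if it is not deep and the infimum is attained. In the latter case all these vectors $az$ are non-zero. Since finitely many monomials have height $\lambda(x)$, their leading monomials have a least element, which we denote by $\pi(x)$.

\begin{lemma}\label{lem:pairing}
The map $\pi$ is an equivariant injection from the paired monomials of $P$ to the monomials of $Q$. If $\varphi$ is close enough to $1$, then the monomials of $P$ that are neither deep nor paired form a set of size at most $3tm|P|$.
\end{lemma}

\begin{proof}
Suppose that $x\prec x'$ and $\pi(x)=\pi(x')$, and let $z,z'$ realize these minima. For a suitable unit $u$, the leading terms of $az'$ and $u\,az$ cancel. The vector $z'-uz$ still has leading monomial $x'$, while its image is zero or has leading monomial smaller than $\pi(x')$. Both cases are impossible, so $\pi$ is injective.

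Now fix $\omega$ and a monomial $x=(e,j)$ with $g_e=1$. It suffices to show that $x$ is neither deep nor paired with probability at most $3t$.

Taking for $z$ a multiple of $e$ gives $\lambda(x)\leq\max_{g\in\Sigma}h(g)$, where $\Sigma$ is the finite set attached to $a$. Hence $\lambda(x)\geq h(1)+t$ has probability at most $t$ when $\varphi$ is close enough to $1$. It remains to bound by $2t$ the probability of the event
\[
\mathcal E=\{-t\leq\lambda(x)-h(1)<t \text{ and the infimum is not attained}\}.
\]

Exhaust $\Gamma$ by an increasing sequence of finite sets $B_n\ni1$. Define $\lambda_n$ like $\lambda(x)$, using only the vectors $z$ supported at positions in $B_n$. Then $\lambda_n$ is a minimum, and $\lambda_n$ decreases to $\lambda(x)$. When $\lambda_n$ is finite, it equals $h(g_n)$ for a unique $g_n\in B_n\Sigma$. On $\mathcal E$, no group element occurs infinitely often in the sequence $(g_n)$, for otherwise the infimum would be attained. As $\varphi$ vanishes at infinity, $\mathcal E$ is contained in $\liminf_n\mathcal E_n$, where
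\[
\mathcal E_n=\{|\lambda_n-h(1)|\leq t \text{ and } \varphi(g_n)\leq 1/2\}.
\]

Write $h=h'+s\varphi$ with $s=h(1)$. The standard normal variable $s$ is independent of $h'$. Fix $h'$ and let $s$ vary. The relative heights
\[
h(g)-h(1)=h'(g)-s\,(1-\varphi(g))
\]
are non-increasing affine functions of $s$, pairwise distinct for almost every $h'$. So, as $s$ grows, the set of vectors $z$ with leading monomial $x$ grows, and the relative height of each $az$ does not increase. Therefore $\psi(s)=\lambda_n-h(1)$ is non-increasing.

Moreover, the real line splits into finitely many intervals on each of which the order of the heights on $B_n\cup B_n\Sigma$ is constant. On such an interval, either $\psi=-\infty$, or $g_n$ is constant and $\psi$ has slope $-(1-\varphi(g_n))$. Thus, on $\mathcal E_n$, the monotone function $\psi$ lies in $[-t,t]$ and has slope at most $-1/2$. This occurs for a set of values of $s$ of Lebesgue measure at most $4t$. Hence $\mathbb P(\mathcal E_n)\leq 4t/\sqrt{2\pi}\leq2t$, and Fatou's lemma gives $\mathbb P(\mathcal E)\leq 2t$.
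\end{proof}

\subsection{Elimination}

\begin{proof}[Proof of Theorem~\ref{th:normal}]
Choose $t$ with $3t|P|<\eps/2$. The \defin{slab} of a basis vector $e$, of $P$ or of $Q$, is the integer $\lfloor h(e)/t\rfloor$. Let $Y$ be the set of basis vectors $v$ of $Q$ such that $a(v,e)\neq0$ for some $e$ in a slab different from that of $v$. Take $\varphi$ so close to $1$ that $|Y|<\eps$ and Lemma~\ref{lem:pairing} applies.

To each paired or deep basis vector $e$ we attach a vector $z_e$ with leading term $e$, of coefficient $1$.
\begin{itemize}
\item If $e$ is paired, we choose $z_e$ so that $az_e$ has leading monomial $\pi(e)$.
\item If $e$ is deep, we choose $z$ with leading term $e$ such that $az$ has height $<h(e)-t$, and we let $z_e$ be the part of $z$ in the slab of $e$.
\end{itemize}
There are countably many candidates, so these choices can be made measurably at position $1$ and then extended equivariantly.

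If $e$ is deep, then $az_e$ is supported in $Y$. Indeed, let $v\notin Y$. If $v$ is not in the slab of $e$, then $(az_e)(v)=0$ by the definition of $Y$. If it is, then $(az_e)(v)=(az)(v)$, and this is zero because $h(v)>h(e)-t$.

Next choose a finite set $B\ni 1$ in $\Gamma$ and a finite set of scalars, and then a number $\gamma>0$, so that the following conditions hold for all paired or deep $e$ outside an invariant set of size $<\eps/2$:
\begin{itemize}
\item $z_e$ and $az_e$ are supported at positions in $g_eB$, and their coefficients lie in the chosen set;
\item the values of $h$ on $g_eB$ lie in $[-1/\gamma,1/\gamma]$ and differ pairwise by at least $\gamma$.
\end{itemize}
Let $T$ and $D$ be the sets of paired, respectively deep, vectors that satisfy these conditions. Let $J$ be the rest of the basis. Then $|J|<\eps$, and $|T|=|\pi(T)|\leq|Q|$.

Put $\theta(e)=z_e$ for $e\in T\cup D$ and $\theta(e)=e$ for $e\in J$. This is an endomorphism of the based module $P$, and it satisfies (3). The map $\theta-\id$ is nilpotent. Indeed, when it is applied to a basis vector, each term of the result either has the same position and a smaller index, or has height smaller by at least $\gamma$. All heights involved lie in $[-1/\gamma,1/\gamma]$, so the number of successive steps is uniformly bounded. Hence $\theta$ is an automorphism.

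Finally, let $w\colon P_T\to Q_{\pi(T)}$ be $a\theta$ followed by the coordinate projection. Keeping only the leading terms gives an isomorphism $w_0\colon e\mapsto c_e\,\pi(e)$, where the $c_e$ are non-zero scalars in a finite set. The map $ww_0^{-1}-\id$ is nilpotent, for the same reason as $\theta-\id$. So $w$ is invertible, which proves (2).
\end{proof}

\section{Proof of Theorem~\ref{th:contraction} on the measured contraction}\label{sect:contraction}

In this section $K=\F_2$. Then $A$ is a Boolean ring, so every $A$-module is flat.

\subsection{Erasing homology classes}

Fix a pmp action and a based module $F$ over it. A \defin{test module} consists of an extension $\Omega$ of this action and a quotient $V=F/u(S)$ over $\Omega$, where $u\colon S\to F$ is a homomorphism of based modules. It has \defin{defect} $<\eta$ if one can take $|S|<\eta$. A \defin{successor} of $V$ is a test module $V'$, over an extension of $\Omega$, such that the pull-back map on $F$ descends to a map $V\to V'$.

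We write $V^{\otimes2}=V\otimes_AV$, and $\tau$ for the exchange of the two factors. A successor gives a map $V^{\otimes2}\to V'^{\otimes2}$ that commutes with $\Gamma$ and $\tau$.

Let $\mathbf H$ be a functor from test modules to abelian groups. We call $\mathbf H$ \defin{erasable}, with constant $C$, if the following holds for every $\eta>0$: whenever $V$ has defect $<\eta$ and $x\in\mathbf H(V)$, there is a successor $V'$ of defect $<C\eta$ such that $x$ maps to $0$ in $\mathbf H(V')$. None of the constants below depends on $F$ or on the initial action.

\begin{lemma}\label{lem:small}
Let $P_j\to\dots\to P_1\to P_0$ be a complex of based modules with $|P_1|<\eta$. After an extension, it has a quotient complex $P'$ of based modules such that $|P'_i|<\eta$ for $1\leq i\leq j$, and $P'_0$ is the quotient of $P_0$ by the span of an invariant part of its basis of size $<\eta$.
\end{lemma}

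\begin{proof}
Suppose that the terms of degrees $1,\dots,i$ already have size $<\eta$, with $i<j$. Apply Theorem~\ref{th:normal} to $\partial_{i+1}\colon P_{i+1}\to P_i$ with a small $\eps$. Put $Y_i=Y$. For $l=i,\dots,1$, let $Y_{l-1}$ be the set of basis vectors that occur in $\partial_le$ for some $e\in Y_l$. By mass transport, $|Y_l|\leq c\,\eps$ for a constant $c$ which depends on $\partial_1,\dots,\partial_i$ but not on $\eps$.

The modules $\theta((P_{i+1})_D)$ in degree $i+1$ and $(P_l)_{Y_l}$ in degrees $l\leq i$ form a subcomplex. The quotient is a complex of based modules. Its term of degree $i+1$ is isomorphic to $(P_{i+1})_{T\cup J}$, of size at most $|P_i|+\eps$. For small $\eps$ this is $<\eta$, and the part removed in degree $0$ has size $<\eta/j$. The lemma follows by induction on $i$.
\end{proof}

\begin{proposition}\label{prop:tor}
For every $j\geq1$, the functor $V\mapsto H_j(\Gamma;V^{\otimes2})$ is erasable with constant $3$.
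\end{proposition}

\begin{proof}
Let $P$ be a non-negatively graded complex of direct sums of based modules, with an augmentation $P\to V$. The terms of $P\otimes_AV$ have no higher group homology, so $(P\otimes_AV)_\Gamma$ computes the hyperhomology of $\Gamma$ with coefficients in $P\otimes_AV$. The augmentation therefore induces a map
\[
H_j\big((P\otimes_AV)_\Gamma\big)\longrightarrow H_j(\Gamma;V^{\otimes2}),
\]
which is natural in $P$, in $V$ and under extensions. By flatness, it is an isomorphism when $P$ is a resolution of $V$.

Let $V=F/u(S)$ with $|S|<\eta$, and let $x\in H_j(\Gamma;V^{\otimes2})$. Continue $S\to F$ by free modules to a resolution of $V$, and represent $x$ by a cycle. This cycle involves finitely many generators. So there is a complex of based modules $P_j\to\dots\to P_0$, with $P_1=S$ and $P_0=F$, such that $x$ comes from a cycle $\xi\in(P_j\otimes_AV)_\Gamma$.

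Let $P'$ be given by Lemma~\ref{lem:small}, with $P'_0=F/F_Y$ and $|Y|<\eta$. By \eqref{eq:coinv}, the image of $\xi$ is a homomorphism from $P'_j$ to the pull-back of $V$. Lift it to $\xi'\colon P'_j\to F$, and put
\[
V'=F\big/\big(u(S)+F_Y+\xi'(P'_j)\big).
\]
This successor has defect $<3\eta$. The complex $P'$ is augmented over $V'$, and $\xi$ maps to $0$ in $(P'_j\otimes_AV')_\Gamma$. By naturality, $x$ maps to $0$ in $H_j(\Gamma;V'^{\otimes2})$.
\end{proof}

\subsection{The diagonal argument}

We attach a cochain complex $C^*(N)$ to each $\F_2\Gamma$-module $N$.

In case (a), let $X$ be the $\F_2$-acyclic manifold. We may assume that it has no boundary. Let $C^*(N)$ be the complex of compactly supported singular cochains of $X/\Gamma$ with local coefficients $N$. These are the equivariant $N$-valued cochains on $X$ that vanish on all simplices missing the preimage of some compact subset of $X/\Gamma$. In case (b), let $C^*(N)$ be the complex of all singular cochains of $B\Gamma$ with local coefficients $N$.

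In both cases $C^*$ is an exact functor. Write $\delta$ for its differential and $\mathcal H^*$ for its cohomology. There are natural isomorphisms
\begin{equation}\label{eq:duality}
\mathcal H^p(N)\simeq H_{d-p}(\Gamma;N).
\end{equation}
In case (b) this is the assumption. In case (a) it follows from Poincaré duality with local coefficients \cite{Spa93} and from the acyclicity of $X$.

\begin{proposition}[after Choi]\label{prop:diagonal}
If $2r<d$, then $V\mapsto\mathcal H^r(V)$ is erasable, with a constant depending only on $d$.
\end{proposition}

\begin{proof}
The map $v\mapsto v\otimes v$ induces an isomorphism from $V$ to $\ker(1+\tau)/\mathrm{im}(1+\tau)$. For a free $A$-module, this says that a symmetric matrix is determined by its diagonal modulo the matrices $y+y^t$, and that every element of $A$ is its own square. The general case follows because a flat module is a filtered colimit of free modules. We obtain a natural equivariant surjection
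\[
q\colon\ker(1+\tau)\to V,\qquad q(v\otimes v)=v,\qquad \ker q=\mathrm{im}(1+\tau).
\]

By Proposition~\ref{prop:tor} and \eqref{eq:duality}, the functor $\mathcal H^p(V^{\otimes2})$ is erasable for $p<d$. By induction, we may assume that $\mathcal H^p(V)$ is erasable for $p<r$. We shall use these two facts at most $3r+1$ times in all, replacing $V$ by a successor each time. This gives the bound on the constant.

Let $\alpha\in C^r(V)$ be a cocycle. Steenrod's products \cite{Ste47} give cochains $u_i=\alpha\smile_i\alpha\in C^{2r-i}(V^{\otimes2})$. They are defined by universal formulas in the faces of a simplex, so they respect equivariance and compact supports. They vanish for $i<0$ and for $i>r$, and they satisfy
\[
\delta u_i=(1+\tau)u_{i-1},\qquad u_r(\sigma)=\alpha(\sigma)\otimes\alpha(\sigma).
\]

\emph{Step 1.} Put $w_i=0$ for $i<0$. We construct $w_i\in C^{2r-i-1}(V^{\otimes2})$, for $i=0,\dots,2r$, such that
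\begin{equation}\label{eq:w}
\delta w_i=u_i+(1+\tau)w_{i-1}.
\end{equation}
Once $w_{i-1}$ is known, the right-hand side is a cocycle, because $(1+\tau)^2=0$. Its degree is $2r-i<d$, so it becomes a coboundary in a successor. Note that $w_{2r}=0$, since its degree is $-1$.

\emph{Step 2.} We make $w_i$ invariant under $\tau$ for $i=2r,\dots,r$ in turn, keeping the equations \eqref{eq:w} of index at most $i$. This holds for $i=2r$. Suppose that it holds for some $i>r$. Since $u_i=0$, we have $\delta w_i=(1+\tau)w_{i-1}$. So $q(w_i)$ is a $V$-valued cocycle, of degree $2r-i-1<r$. In a successor it equals $\delta q(y)$ for some $\tau$-invariant cochain $y$. Then $w_i+\delta y=(1+\tau)y'$ for some cochain $y'$, and
\[
(1+\tau)w_{i-1}=\delta w_i=(1+\tau)\delta y'.
\]
Replace $w_{i-1}$ by $w_{i-1}+\delta y'$. It is now $\tau$-invariant, and its coboundary has not changed.

At the end $w_r$ is $\tau$-invariant. Applying $q$ to \eqref{eq:w} for $i=r$ gives $\delta q(w_r)=q(u_r)=\alpha$.
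\end{proof}

\subsection{From erasability to contraction}

\begin{proof}[Proof of Theorem~\ref{th:contraction}]
First let $k>d/2$. By Proposition~\ref{prop:diagonal} and \eqref{eq:duality}, the functor
\[
V\mapsto H_k(\Gamma;V)=H_k\big((P_*\otimes_AV)_\Gamma\big)
\]
is erasable, with a constant $C$ depending only on $d$.

Start from the action on a point, and apply Theorem~\ref{th:normal} to $\partial_k\colon P_k\to P_{k-1}$. Let $F=(P_k)_D$ and let $\kappa\colon F\to P_k$ be the restriction of $\theta$. The image of $\partial_k\kappa$ lies in $(P_{k-1})_Y$, so $(\partial_k\kappa)^t$ factors through a based module of size $<\eps$. Its cokernel $V$ is therefore a test module of defect $<\eps$.

By \eqref{eq:coinv}, the composite $P_k\xrightarrow{\kappa^t}F\to V$ is a $k$-cycle with coefficients in $V$. It becomes a boundary in a successor $V'=F/u(S)$ with $|S|<C\eps$. The chain that it bounds involves only a finitely generated free summand $P'$ of $P_{k+1}$. By projectivity, we can thus write
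\[
\kappa^t=\xi\circ(\partial_{k+1}|_{P'})^t+u\,\zeta
\]
for some $\xi\colon P'\to F$ and $\zeta\colon P_k\to S$. Transposing gives $\kappa=\partial_{k+1}\xi^t+\zeta^tu^t$.

Let $p_T,p_D,p_J$ be the coordinate projections of $P_k$, and let $\ell$ be a left inverse of $\partial_k\theta$ on $(P_k)_T$. Put $b=\theta\ell$ and $b'=\xi^tp_D\theta^{-1}$. Then
\begin{align*}
\theta p_T\theta^{-1}&=b\,\partial_k\theta p_T\theta^{-1}=b\,\partial_k+b\,\partial_k\theta(p_D+p_J)\theta^{-1},\\
\theta p_D\theta^{-1}&=\partial_{k+1}b'+\zeta^tu^tp_D\theta^{-1}.
\end{align*}
Add these two identities and the term $\theta p_J\theta^{-1}$. This gives $\id=b\,\partial_k+\partial_{k+1}b'+f$, where $f$ factors through $(P_{k-1})_Y\oplus(P_k)_J\oplus S$. This module has size $<(C+2)\eps$, and $\eps$ is arbitrary.

Now let $k<d/2$, in case (b). Proposition~\ref{prop:diagonal} says that $H^k(\Gamma;V)$ is erasable. This group is computed in the same way from the transposed complex $(P_*,\partial^t)$, all of whose terms are based. The argument above applies to that complex, and we transpose the resulting identity.
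\end{proof}

\section{Proof of Theorems~\ref{th:singer} and~\ref{th:action} on $\ell^2$-Betti numbers}\label{sect:char0}

It remains to show that an integral matrix which is invertible modulo $2$ has full von Neumann rank. This is the second use of the Haagerup property.

\begin{lemma}\label{lem:length}
Let $K=\Z/2^m$ and $0\leq l<m$. If $2^l\id_P$ factors through a based module $Q$, then $(m-l)|P|\leq m|Q|$.
\end{lemma}

\begin{proof}
Write $2^l\id_P=ba$ with $a\colon P\to Q$, and fix $t>0$. Let $z$ have leading monomial $(e,j)$ with $j<m-l$. The coefficient of $e$ in $baz=2^lz$ is non-zero. So the support of $az$ contains some $v$ with $b(e,v)\neq0$. Consequently $(e,j)$ is not deep for $a$, provided that $h(v)\geq h(e)-t$ for all $v$ with $b(e,v)\neq0$. When $\varphi$ is close enough to $1$, this proviso holds for all $e$ outside a set of size at most $t|P|$.

By Lemma~\ref{lem:pairing}, the paired monomials then form a set of size at least $(m-l)|P|-4tm|P|$, which injects equivariantly into the monomials of $Q$. Let $t$ tend to $0$.
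\end{proof}

\begin{proposition}\label{prop:lift}
Let $K=\Z$ and let $c$ be an endomorphism of a based module $P$. Then $\rk(\id-2c)=|P|$.
\end{proposition}

\begin{proof}
Apply Theorem~\ref{th:normal} over $\Q$ to $a=\id-2c$. Choose an integer $n>0$ such that the maps
\[
\kappa=n\,\theta|_{P_D}\colon P_D\to P,\qquad \kappa'=n\,p_D\theta^{-1}\colon P\to P_D
\]
have integral entries. Then $\kappa'\kappa=n^2\id$, and the image of $a\kappa$ lies in $P_Y$.

Modulo $2^m$, the map $a$ has the inverse $\sum_{i<m}(2c)^i$. Therefore $n^2\id_{P_D}=(\kappa'a^{-1})(a\kappa)$ factors through $P_Y$ modulo $2^m$. Let $l$ be the $2$-adic valuation of $n^2$. Lemma~\ref{lem:length} gives $(m-l)|D|\leq m|Y|$ for all $m>l$. Since $l$ does not depend on $m$, we get $|D|\leq|Y|<\eps$.

By (2) of Theorem~\ref{th:normal}, it follows that $\rk a\geq|T|=|P|-|D|-|J|>|P|-2\eps$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{th:singer} and~\ref{th:action}]
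The fundamental group of a closed aspherical manifold is of type $\FP_\infty$ and satisfies mod $2$ Poincaré duality. So we can choose $E_*$ as in case (b) of Theorem~\ref{th:contraction} for Theorem~\ref{th:singer}, and as in case (a) for Theorem~\ref{th:action}.

Let $n_k$ be the rank of $E_k$. By \cite[Chapter 6]{Luc02},
\[
\beta_k^{(2)}(\Gamma)=n_k-\rk\partial_k-\rk\partial_{k+1},
\]
where, if $E_{k+1}$ is infinitely generated, $\rk\partial_{k+1}$ is the supremum of the ranks on its finitely generated free summands.

Take $b,b',f$ from Theorem~\ref{th:contraction}. Lift $b$, $b'$ and the two factors of $f$ to matrices over $\Z$ with entries $0$ and $1$. Keeping the same names for the lifts, we obtain
\[
\id_{P_k}-2c=b\,\partial_k+\partial_{k+1}b'+f
\]
for some integral $c$, with $\rk f<\eps$. Proposition~\ref{prop:lift} now gives
\[
n_k\leq\rk\partial_k+\rk\partial_{k+1}+\eps .
\]
Hence $\beta_k^{(2)}(\Gamma)\leq\eps$ for every $\eps>0$. The assertion on $\chi(M)$ follows from the formula $\chi(M)=\sum_k(-1)^k\beta_k^{(2)}(\Gamma)$.
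\end{proof}

\section{Proof of Proposition~\ref{prop:examples} on examples}\label{sect:examples}

Let $\Lambda$ be a-T-menable with a finite classifying space. Davis's reflection trick \cite[Section 11.1]{Dav08} produces a closed aspherical manifold whose fundamental group contains $\Lambda$ and is a subgroup of $G=W\rtimes\Lambda$. Here $W$ is a right-angled Coxeter group whose generating set $\mathcal S$ is permuted freely by $\Lambda$, with finitely many orbits. We show that $G$ is a-T-menable, following the argument of Cornulier, Stalder and Valette for wreath products \cite{CSV12}.

By the description of a-T-menability through measured walls (see \cite{CSV12}), there is a $\Lambda$-invariant measure $\nu$ on the space of subsets $H\subset\Lambda$ such that
\[
\rho(g)=\nu\{H: 1\in H,\ g\notin H\}
\]
is finite for all $g$ and tends to infinity. Fix an equivariant map $p\colon\mathcal S\to\Lambda$, and let $W_H$ be the subgroup of $W$ generated by $p^{-1}(H)$.

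The group $G$ acts on the set of pairs $(H,wW_H)$, preserving the measure given by $\nu$ and by counting cosets. Let $\mathcal B=\{(H,W_H):1\in H\}$. For $\gamma=wg$ with $w\in W$ and $g\in\Lambda$, we have $\gamma\mathcal B=\{(H,wW_H):g\in H\}$. Let $\psi(\gamma)$ be the measure of $\gamma\mathcal B\,\triangle\,\mathcal B$, and let $L\subset\Lambda$ be the finite set formed by $1$, $g$ and the images under $p$ of the letters of a reduced word for $w$.

A set $H$ contributes to $\psi(\gamma)$ only if it separates two points of $L$. So $\psi$ is finite, and it is conditionally negative definite. Every $H$ that contains $1$ and misses a point of $L$ does contribute, so $\psi(\gamma)\geq\max_L\rho$.

The word length of $w$ is also a conditionally negative definite function of $\gamma$, by \cite{BJS88} and because $\Lambda$ preserves $\mathcal S$. A bound on the sum of these two functions confines $g$ and the letters of $w$ to finite sets, and it bounds the length of $w$. The sum is therefore proper, and $G$ is a-T-menable. \qed

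\end{document}
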